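# Hypoelliptic heat kernels near the diagonal: singular points, arbitrary drift and relative errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the near-diagonal heat kernel expansion of Colin de Verdière, Hillairet and Trélat in three ways. Our expansion is uniform to all orders in the base point, across an arbitrary singular set. It holds for every drift under the parabolic Hörmander condition. For horizontal drift, we also approximate the kernel with relative error of any prescribed order in the region $d(x,y)\le t^\alpha$, for every $\alpha>0$. As an application, we obtain a heat trace formula with relative error $O(t)$ on every smooth closed sub-Riemannian manifold.

## 1. Known results

Let $p$ be the heat kernel of $\sum_{i=1}^mX_i^2+X_0-V$. Suppose that $X_1,\dots,X_m$ are bracket generating and that $X_0$ is a smooth combination of them. Extending Ben Arous's diagonal expansion [BA], Theorem A of [CHT1] gives, in privileged coordinates at $q$,

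$$|\varepsilon|^{Q(q)}p(\varepsilon^2\sigma,\delta_\varepsilon x,\delta_\varepsilon x')\sim \hat e^q(\sigma,x,x')+\sum_{j\ge1}\varepsilon^jf_j^q(\sigma,x,x').\tag{1}$$

Here $\hat e^q$ is the heat kernel of the nilpotentization. The result has three limitations.

**Uniformity.** Expansion (1) is uniform in $q$ only along strata with constant growth vector. The general trace expansions of the sequel [CHT2] assume a stratified nilpotentizable structure or a real analytic one. For arbitrary smooth structures there are the two-sided bounds of Fefferman and Phong [FP]. Mohsen [Mo1, Mo2] describes tangent cones at moving base points as limits in a Grassmannian, and indicates in [Mo2] that they govern the leading term of heat and Weyl asymptotics. We use that description and claim no novelty for it.

**Drift.** A variant in [CHT1] allows brackets of length two in $X_0$, but no more. Under the parabolic Hörmander condition there are diagonal results [Ta, Pa] and results for chains of equations [Pi]. Perruchaud [Pe] proves a full expansion for planar kinetic Brownian motion. He describes as conjectural the general principle that the bracket filtration governs the small-scale behaviour of such kernels.

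**Range.** Expansion (1) concerns distances $O(\sqrt t)$. The general off-diagonal expansions of [NS] are uniform on compact sets avoiding the diagonal and abnormal minimizers. Between these regimes, uniform asymptotics are known for explicit models, for example [LMZ, CLTY].

Theorem 1 below removes the first two limitations. Theorem 3 extends the range, and Theorem 4 gives explicit diagonal formulas.

## 2. Statements

### Setting

Let $M$ be an $n$-manifold with a smooth positive density $\mu$, and let $\Omega$ be an open subset of its interior. Let $D_i=X_i+b_i$, $0\le i\le m$, be smooth real first-order operators on $\Omega$, with $X_i$ a vector field and $b_i$ a function. Put

$$L=D_1^2+\dots+D_m^2+D_0.$$

Let $e^{t\mathcal L}$ be any strongly continuous semigroup on $L^2(M,\mu)$ such that $\mathcal L$ extends $L|_{C_c^\infty(\Omega)}$ and $\mathcal L^*$ extends $L^*|_{C_c^\infty(\Omega)}$. This allows arbitrary boundary conditions. Write $p(t,x,y)$ for its kernel on $\Omega\times\Omega$.

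Let $\mathfrak f$ be the free Lie algebra on $e_0,\dots,e_m$, graded so that $e_0$ has weight 2 and the other generators have weight 1. We call $D_0=0$ the **horizontal case**. In that case we instead take $\mathfrak f=\mathbb Re_0\oplus\mathrm{Free}(e_1,\dots,e_m)$, with $e_0$ central. In both cases $e_i\mapsto D_i$ extends to a homomorphism $u\mapsto D_u=X_u+b_u$.

We assume the parabolic Hörmander condition:

**(H)** There is an $s$ such that, at each $q\in\Omega$, the vectors $X_z(q)$ span $T_qM$ as $z$ runs over elements of weight at most $s$ in the ideal generated by $e_1,\dots,e_m$.

The operators of (1) belong to the horizontal case, up to an additive constant. Indeed, on a relatively compact set and for large $C$,

$$\sum X_i^2+\sum a_iX_i-V=\sum(X_i+a_i/2)^2+\beta^2-C\tag{2}$$

with $\beta$ smooth and positive. We take $D_{m+1}=\beta$. The constant only multiplies the kernel by $e^{-Ct}$.

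### Notation

Fix $r\ge\max(s,2)$ and put $\kappa=r+1-s$. Let $\mathfrak g=\mathfrak f/\mathfrak f_{>r}$, identified as a vector space with $\mathfrak f_{\le r}$. It carries the Campbell–Hausdorff group law, dilations $\delta_\varepsilon$ ($\varepsilon\in\mathbb R$), and left-invariant fields $\hat X_u$.

Let $\mathfrak n$ be the ideal generated by $e_1,\dots,e_m$. Extend these generators to a homogeneous basis $e_1,\dots,e_N$ of $\mathfrak n$, with weights $d_j$. Put $d_0=2$ and $\nu=\sum_{j\ge1}d_j$. Declare $e_0,\dots,e_N$ orthonormal, and write $X_j=X_{e_j}$, and similarly for other operators. The $e_0$-coordinate $\tau:\mathfrak g\to\mathbb R$ is a homomorphism with kernel $\mathfrak n$.

Let $h$ be the function on $\{\tau>0\}$ whose restriction to $\{\tau=t\}$ is the density at time $t$ of the diffusion started at $0$ with generator

$$\hat L=\hat X_1^2+\dots+\hat X_m^2+\hat X_0.$$

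In the horizontal case, $h(te_0+z)=h_t(z)$ is the usual heat kernel of the free nilpotent group $\mathfrak n$.

For small $u\in\mathfrak g$, put $\Phi_q(u)=e^{X_u}(q)$. Then

$$e^{D_u}f(q)=E_q(u)f(\Phi_q(u)),\qquad E_q(u)=\exp\int_0^1b_u(e^{\sigma X_u}q)\,d\sigma .$$

For $\varepsilon\ne0$ define

$$A_{q,\varepsilon}:\mathfrak n\to T_qM,\quad z\mapsto X_{\delta_\varepsilon z}(q),\qquad \mathfrak h(q,\varepsilon)=\ker A_{q,\varepsilon},$$

$$\Lambda(q,\varepsilon)^2=\sum_{1\le j_1<\dots<j_n\le N}\varepsilon^{2(d_{j_1}+\dots+d_{j_n})}\mu_q(X_{j_1},\dots,X_{j_n})^2 .$$

Thus $\mathfrak h(q,\varepsilon)$ lies in the compact Grassmannian $\mathrm{Gr}$ of codimension-$n$ subspaces of $\mathfrak n$. The Jacobian $\Lambda$ of $A_{q,\varepsilon}$ is the volume function of Nagel, Stein and Wainger [NSW].

Fix an open set $U\Subset\Omega$. The proof provides a small ball $B_2\subset\mathfrak g$ about $0$. Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Define the **model kernel** $p_r$ by

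$$\int p_r(t,q,y)f(y)\,d\mu(y)=\int_{\tau(u)=t}\chi(u)h(u)\,e^{D_u}f(q)\,du .$$

Approximations of this kind were used by Kusuoka and Stroock [KS] to bound heat kernels.

### Results

**Theorem 1 (uniform expansion, arbitrary drift).** Assume (H), and let

$$\mathcal O=\{(q,\varepsilon,v,w)\in U\times\mathbb R\times\mathfrak g^2:\ \tau(w)>\tau(v),\ \ \delta_\varepsilon v,\delta_\varepsilon w\in B_2\}.$$

There is a smooth map $a$ from $\mathcal O$ to the Schwartz space $\mathcal S(\mathfrak n)$ such that, for $\varepsilon\neq0$,

$$\Lambda(q,\varepsilon)\,p\big(\varepsilon^2\tau(w-v),\Phi_q(\delta_\varepsilon v),\Phi_q(\delta_\varepsilon w)\big)=\int_{\mathfrak h(q,\varepsilon)}a(q,\varepsilon,v,w;z)\,dz,\tag{3}$$

and $a(q,0,v,w;z)=h(v^{-1}zw)$. The kernel $p_r$ has the same representation, with an amplitude $a+O(\varepsilon^\kappa)$.

The function $F=\int_{\mathfrak h}a\,dz$ is smooth on $\mathcal O\times\mathrm{Gr}$. By Taylor's formula, for every $J$ the left side of (3) therefore equals

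$$\sum_{j<J}\varepsilon^jF_j\big(q,\mathfrak h(q,\varepsilon);v,w\big)+O(|\varepsilon|^J),$$

with smooth functions $F_j$. Since $\mathrm{Gr}$ is compact, **the remainder is locally uniform in $(q,v,w)$, whatever the singular set is.**

All the singular behaviour is carried by $\Lambda$ and $\mathfrak h$. For the Grushin fields $\partial_x,x\partial_y$ and $r=2$, we have $\Lambda=\varepsilon^2\sqrt{x^2+\varepsilon^2}$, and $\mathfrak h$ is spanned by $\varepsilon e_2-x[e_1,e_2]$.

For fixed $q$, let $\mathcal D^l_q=\operatorname{span}\{X_j(q):j\ge1,\ d_j\le l\}$. Choose $I\subset\{1,\dots,N\}$ such that the $X_i(q)$ with $i\in I$, $d_i\le l$, form a basis of $\mathcal D_q^l$ for every $l$. Put $\mathfrak c=\operatorname{span}\{e_i:i\in I\}$ and $Q(q)=\sum_{i\in I}d_i$.

**Corollary 2.** Under (H), the function

$$G(\varepsilon,\sigma,x,x')=|\varepsilon|^{Q(q)}p\big(\varepsilon^2\sigma,\Phi_q(\delta_\varepsilon x),\Phi_q(\delta_\varepsilon(\sigma e_0+x'))\big),\qquad \sigma>0,\ x,x'\in\mathfrak c,$$

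extends smoothly across $\varepsilon=0$. At $\varepsilon=0$ it is a probability density in $x'$ for the measure $\mu_q((X_i)_{i\in I})\,dx'$. It is smooth in $q$ along any submanifold on which the dimensions of the $\mathcal D^l_q$ are constant.

This contains (1). For general drift, it shows that the bracket filtration governs the kernel around the drift trajectory, as predicted in [Pe].

**Theorem 3 (relative error in a larger region).** Assume (H), the horizontal case, and that $e^{t\mathcal L}$ preserves positivity. Let $d$ be the sub-Riemannian distance. If $0<\alpha<1/2$ and $r\ge3s/\alpha$, then as $t\to0$

$$p(t,q,y)=p_r(t,q,y)\big(1+O(t^{1+\alpha r-3s})\big),$$

uniformly for $q$ in compact subsets of $U$ and $d(q,y)\le t^\alpha$.

The region includes cut points, endpoints of abnormal minimizers and singular points. In it $p$ can be as small as $\exp(-ct^{2\alpha-1})$, so an additive error $O(t^\infty)$ would not suffice. The theorem reduces the asymptotics there to an integral of the single function $h$. It does not evaluate $h$ at infinity.

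Fix any connection $\nabla$ on $TM$, and for small $z$ put

$$\mathrm{Td}_q(z)=\det\Big(\int_0^1e^{\sigma\nabla X_z(q)}d\sigma\Big)^{-1}.$$

This is independent of $\nabla$ when $X_z(q)=0$. Let $\mathcal F$ be the Euclidean Fourier transform on $\mathfrak n$.

**Theorem 4 (the diagonal).** Assume (H) and the horizontal case, and put $\varepsilon=\sqrt t$. Locally uniformly in $q\in U$,

$$p(t,q,q)=\frac{1+O(t^{\kappa/2})}{\Lambda(q,\varepsilon)}\int_{\mathfrak h(q,\varepsilon)}h_1(z)\,e^{b_{\delta_\varepsilon z}(q)}\,\mathrm{Td}_q(\delta_\varepsilon z)\,\chi(te_0+\delta_\varepsilon z)\,dz.\tag{4}$$

If $r\ge s+1$, then, with $d\xi$ the density dual to $\mu_q$,

$$p(t,q,q)=\frac{1+O(t)}{(2\pi)^n}\int_{T_q^*M}\mathcal Fh_1(A_{q,\sqrt t}^*\,\xi)\,d\xi.\tag{5}$$

The error $O(t)$ in (5) cannot be improved in general.

**Corollary 5 (heat trace).** Let $M$ be closed, and let $X_1,\dots,X_m$ be smooth and bracket generating of step at most $s$. Let $\lambda_j$ be the eigenvalues of $-\Delta=\sum X_i^*X_i$. Take $\mathfrak n$ free of rank $m$ and step $s+1$. Then, with Liouville measure on $T^*M$,

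$$\operatorname{Tr}e^{t\Delta}=\frac{1+O(t)}{(2\pi)^n}\int_{T^*M}\mathcal Fh_1\Big(\big(t^{d_j/2}\langle\xi,X_j(q)\rangle\big)_{j=1}^N\Big)\,dq\,d\xi .$$

For $f\in C_c^\infty(\mathbb R)$, let $H_f$ be the convolution kernel of $f(-\sum_{i=1}^m\hat X_i^2)$. Then

$$\sum_jf(t\lambda_j)=(2\pi)^{-n}\int_{T^*M}\mathcal FH_f(A^*_{q,\sqrt t}\,\xi)\,dq\,d\xi+o(\operatorname{Tr}e^{t\Delta}).$$

We do not prove the last formula for a sharp cutoff $f$.

## 3. Lifting

Fix $U\Subset U_1\Subset\Omega$. By (H), there is a ball $B\subset\mathfrak g$ about $0$ on which $\Psi_q=(\tau,\Phi_q)$ is a submersion into $\mathbb R\times\Omega$, for all $q\in\overline U_1$. We shrink $B$ when needed.

A smooth function $c(q,u)$ has **order $\ge l$** if $c(q,\delta_\varepsilon u)=O(|\varepsilon|^l)$. By Taylor's formula it is then a finite sum $\sum u^\gamma c_\gamma(q,u)$, with $c_\gamma$ smooth and monomials of weight at least $l$. Hence $\varepsilon^{-l}c(q,\delta_\varepsilon u)$ is **tempered**, in the following sense: it is smooth across $\varepsilon=0$, and each derivative is bounded by a polynomial in $u$ while $(q,\varepsilon,\delta_\varepsilon u)$ stays in a compact subset of its domain.

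For functions $\phi$ on $\mathbb R\times\Omega$, put $T_q\phi=E_q\cdot(\phi\circ\Psi_q)$. The next lemma is a form of the Rothschild–Stein lifting [RS], proved along the lines of Goodman [Go]. For Theorem 3 it matters that the correction uses only fields of weight at most $s$.

**Lemma 6.** For $0\le i\le N$ there are operators on $B$,

$$\tilde D_i=\hat X_i+\sum_{j\ge1,\ d_j\le s}c_{ij}(q,u)\hat X_j+c_i(q,u),$$

with smooth coefficients $c_{ij},c_i$ of order $\ge r+1-d_i$, such that $\tilde D_iT_q=T_q(D_i+\tau(e_i)\partial_t)$.

*Proof.* Differentiating in $u$ in the direction $v$ gives

$$\partial_v(e^{D_u})=e^{D_u}\int_0^1e^{-\sigma D_u}D_ve^{\sigma D_u}\,d\sigma .$$

The integrand is a first-order differential operator. By Taylor's formula in $\sigma$, the integral equals $D_{\psi(\operatorname{ad}u)v}+O(|u|^{r+1}|v|)$. Here $\psi(\lambda)=\sum_{l=0}^r(-\lambda)^l/(l+1)!$, and brackets are taken in $\mathfrak f$.

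Take $v=\hat X_i(u)$. The formula for the differential of the exponential map gives $\psi(\operatorname{ad}u)v=e_i$ in $\mathfrak g$. In $\mathfrak f$ this element is therefore $e_i+y(u)$, where $y(u)\in\mathfrak f_{>r}$ and $y(\delta_\varepsilon u)=\varepsilon^{-d_i}\delta_\varepsilon y(u)$. Consequently

$$\hat X_iT_q\phi-T_q(D_i+\tau(e_i)\partial_t)\phi=E_q\,d\phi(\rho_i)+\rho_i'\,T_q\phi,$$

where $\rho_i(q,u)\in T_{\Phi_q(u)}M$ and $\rho_i'(q,u)\in\mathbb R$ have order $\ge r+1-d_i$.

For small $B$, the vectors $d\Phi_q(\hat X_j)$ with $j\ge1$, $d_j\le s$, span the tangent space. Let $(c_{ij})_j$ be the least-norm solution of $\sum_jc_{ij}\,d\Phi_q(\hat X_j)=-\rho_i$. Put $c_i=-\rho_i'-\sum_jc_{ij}\hat X_j\log E_q$. These coefficients have the required properties. ∎

Let $\tilde X_i$ be the vector part of $\tilde D_i$, and define $\tilde X_v$ by linearity. It is $\Psi_q$-related to $X_v+\tau(v)\partial_t$. Put $\tilde L=\sum_{i=1}^m\tilde D_i^2+\tilde D_0$. Then

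$$\tilde LT_q=T_q(\partial_t+L),\qquad \varepsilon^{d_i}\delta_\varepsilon^*\tilde D_i=\hat X_i+\varepsilon^\kappa(\text{an operator with tempered coefficients}).\tag{6}$$

## 4. A parametrix on the group

Adjoints on $\mathfrak g$ refer to Lebesgue measure, which is Haar measure. Let $\mathcal V_j$ be the space of smooth functions $g$ on $\{\tau>0\}$ that are Schwartz on $\{\tau=1\}$ and satisfy

$$g(\delta_\lambda u)=\lambda^j|\lambda|^{-\nu}g(u)\qquad(\lambda\ne0).$$

We give it the Schwartz topology of that slice.

**Lemma 7.** We have $h\in\mathcal V_0$. For $j\ge-1$, the convolution $g*h(u)=\int g(v)h(v^{-1}u)\,dv$ maps $\mathcal V_j$ continuously to $\mathcal V_{j+2}$, and $\hat L^*(g*h)=-g$.

*Proof.* The diffusion $\xi_t$ solves a triangular system, so it does not explode. It satisfies $\tau(\xi_t)=t$, and $\delta_\lambda\xi_t$ has the law of $\xi_{\lambda^2t}$. Its Green measure $h=\int_0^\infty\mathrm{law}(\xi_t)\,dt$ is locally finite, and Itô's formula gives $\hat L^*h=-\mathrm{Dirac}_0$.

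By Hörmander's theorem [Hö], $h$ is smooth off $0$. It vanishes for $\tau<0$. On the unit sphere, all its derivatives are therefore $O(\tau^l)$ for every $l$. By homogeneity, $h$ is Schwartz on $\{\tau=1\}$.

Let $g\in\mathcal V_j$ with $j\ge-1$. Every moment of $|g|$ on $\{0<\tau<1\}$ is bounded by a seminorm of $g$, because $\int_0^1t^{j/2}dt<\infty$. For $\tau(u)=1$, write

$$g*h(u)=\int_{0<\tau(v)<1/2}g(v)h(v^{-1}u)\,dv+\int_{0<\tau(w)<1/2}g(uw^{-1})h(w)\,dw .$$

In each integral, the factor containing $u$ is evaluated in $\{1/2\le\tau\le1\}$. Since the group law is polynomial, its Schwartz seminorms in $u$ grow at most polynomially in the integration variable. This proves the Schwartz property and continuity. Homogeneity follows by substitution. The equation follows from left invariance and $\hat L^*h=-\mathrm{Dirac}_0$. ∎

**Lemma 8.** There is a function $k(q,u)$ on $U_1\times\{\tau>0\}$, supported in $u\in\operatorname{supp}\chi$, with the following properties.

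1. Put $K(q,\varepsilon,u)=|\varepsilon|^\nu k(q,\delta_\varepsilon u)$. Then $K(q,\varepsilon,\sigma e_0+\cdot)$ extends to a smooth $\mathcal S(\mathfrak n)$-valued function of $(q,\varepsilon,\sigma)\in U_1\times\mathbb R\times(0,\infty)$, and $K=h+O(\varepsilon^\kappa)$.
2. The function $\tilde L^*k$, extended by zero, is smooth on $U_1\times\mathfrak g$.

*Proof.* By (6), there is a Taylor expansion

$$\varepsilon^2\delta_\varepsilon^*\tilde L^*\sim\hat L^*+\sum_{j\ge\kappa}\varepsilon^jL_j.$$

The $L_j$ have polynomial coefficients, depend smoothly on $q$, and map $\mathcal V_i$ to $\mathcal V_{i+j-2}$. Define

$$k_0=h,\qquad k_j=\Big(\sum_{\kappa\le i\le j}L_ik_{j-i}\Big)*h\in\mathcal V_j .$$

By Lemma 7, $\sum\varepsilon^jk_j$ solves the rescaled equation as a formal series. Also $k_j=0$ for $0<j<\kappa$.

On $\{\tau=1\}$, Borel's lemma in the Fréchet space $C^\infty(U_1;\mathcal S)$ gives a smooth family with this Taylor series. Average it under $(\varepsilon,u)\mapsto(-\varepsilon,\delta_{-1}u)$ and multiply by $\chi(\delta_\varepsilon u)$. Neither operation changes the series. Call the result $K$.

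The symmetry makes the definition $k(q,\delta_\varepsilon u)=|\varepsilon|^{-\nu}K(q,\varepsilon,u)$ consistent for both signs of $\varepsilon$. On $\{\tau=\sigma\}$ we have $K(q,\varepsilon,u)=\sigma^{-\nu/2}K(q,\varepsilon\sqrt\sigma,\delta_{1/\sqrt\sigma}u)$. This proves the first property.

The family $\varepsilon^2|\varepsilon|^\nu(\tilde L^*k)(q,\delta_\varepsilon u)$ is obtained from $K$ by an operator with tempered coefficients. On $\{\tau=1\}$ it is thus a smooth Schwartz family with zero Taylor series. Hence every derivative of $\tilde L^*k$ is $O(\tau^l)$ for every $l$. This proves the second property. ∎

## 5. Return to the manifold

For $g$ supported in $\operatorname{supp}\chi$, let $\mathcal P[g](t,q,y)$ be the density, with respect to $dt\,d\mu(y)$, of the image of $gE_q\,du$ under $\Psi_q$. This is integration over the fibres of a submersion. It preserves smoothness and positivity, and it is bounded in the sup norm on each time slice. The $y$-supports lie in a fixed compact subset of $\Omega$.

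We have $p_r=\mathcal P[\chi h]$. Transposing (6) gives

$$(\partial_t-L_y^*)\mathcal P[g]=-\mathcal P[\tilde L^*g]\qquad(t>0).\tag{7}$$

By (H) and [Hö], both $\partial_t-L$ and $\partial_t-L^*$ are hypoelliptic. In particular $e^{t\mathcal L}f$ is smooth on $(0,\infty)\times\Omega$ for $f\in L^2$.

Suppose that $P(t,y)$ is smooth for $t>0$, with $y$-supports in a fixed compact subset of $\Omega$. Suppose also that, as $t\to0$, it is bounded in $L^1$ and converges weakly to the Dirac mass at $q$. Differentiating $\langle P(\sigma),e^{(t-\sigma)\mathcal L}f\rangle$ gives Duhamel's formula

$$\langle P(t),f\rangle-e^{t\mathcal L}f(q)=\int_0^t\big\langle(\partial_\sigma-L^*)P(\sigma),e^{(t-\sigma)\mathcal L}f\big\rangle\,d\sigma,\tag{8}$$

where the integral may be improper at $0$. Both $\mathcal P[k]$ and $p_r$ satisfy these hypotheses, because $h$ has mass one on each slice.

**Lemma 9.** Let $R\in C^\infty(\mathbb R\times U_1\times\Omega)$ vanish for $t\le0$ and have $y$-support in a fixed compact set. Then

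$$W(t,q,\cdot)=\int_0^te^{(t-\sigma)\mathcal L^*}R(\sigma,q,\cdot)\,d\sigma,$$

extended by zero to $t\le0$, is smooth on $\mathbb R\times U_1\times\Omega$.

*Proof.* Consider the pairs $(W,R)\in L^2_{\rm loc}\times C^\infty$ on $\mathbb R\times\Omega$ with $(\partial_t-L^*)W=R$. They form a closed subspace, hence a Fréchet space. By hypoellipticity and the closed graph theorem, $(W,R)\mapsto W$ maps it continuously into $C^\infty(\mathbb R\times\Omega)$. Our pair is a smooth function of $q$ with values in this subspace. ∎

Apply (7), (8) and Lemma 9 with $R=-\mathcal P[\tilde L^*k]$. We obtain

$$p=\mathcal P[k]-W,\qquad W\in C^\infty(\mathbb R\times U_1\times\Omega),\quad W=0\text{ for }t\le0.\tag{9}$$

## 6. Proofs of Theorem 1 and Corollary 2

Uniformity comes from the fact that the fibre of $\Phi_q$ over $q$ is exactly linear, and that the Jacobian along it factors exactly.

**Lemma 10.** For a small ball $B_1\subset B$, all $q\in U$ and all $\varepsilon\neq0$, the following holds. If $g\in C_c^\infty(\mathfrak n\cap\delta_\varepsilon^{-1}B_1)$, then the image of $g\,dz$ under $\Phi_q\circ\delta_\varepsilon$ has, at $q$, the $\mu$-density

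$$\frac1{\Lambda(q,\varepsilon)}\int_{\mathfrak h(q,\varepsilon)}g(z)\,\mathrm{Td}_q(\delta_\varepsilon z)\,dz .$$

*Proof.* In a chart, $X_z$ has Lipschitz constant $\ell=O(|z|)$. Gronwall's inequality gives

$$|\Phi_q(z)-q-X_z(q)|\le\ell e^\ell|X_z(q)|.$$

So for small $z$, $\Phi_q(z)=q$ if and only if $X_z(q)=0$.

For such $z$, the variational equation in the direction $z'$ is $\dot\eta=\nabla X_z(q)\eta+X_{z'}(q)$, with $\eta(0)=0$. It has constant coefficients. Hence at $z\in\mathfrak h(q,\varepsilon)$,

$$d(\Phi_q\circ\delta_\varepsilon)(z)=\Big(\int_0^1e^{\sigma\nabla X_{\delta_\varepsilon z}(q)}d\sigma\Big)A_{q,\varepsilon}.$$

Its Jacobian is $\Lambda(q,\varepsilon)/\mathrm{Td}_q(\delta_\varepsilon z)$. The coarea formula finishes the proof. ∎

**Straightening the other fibres.** Let $u\star v$ be the time-one flow of $\tilde X_v$ from $u$. It depends smoothly on $q$, equals $u+v$ up to quadratic terms, and satisfies

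$$\tau(u\star v)=\tau(u)+\tau(v),\qquad\Phi_q(u\star v)=e^{X_v}\Phi_q(u).$$

Near the origin, the equation $v\star u=z\star w$ has unique smooth solutions $u=\mathbf u(q,v,w,z)$ and $z=\mathbf z(q,v,w,u)$. Shrink $B_1$, and then choose $B_2\subset B_1$, so that for $q\in U$ and $v,w\in B_2$:

- $z\mapsto\mathbf u$ is a diffeomorphism from $B_1$ onto its image;
- the image of $\frac12B_1$ contains $B_2$;
- $\Phi_q(v)\in U_1$.

These choices do not depend on $\chi$. Put

$$\mathbf u_\varepsilon(z)=\delta_\varepsilon^{-1}\mathbf u(q,\delta_\varepsilon v,\delta_\varepsilon w,\delta_\varepsilon z).$$

By (6) and smooth dependence of flows, the product $\delta_\varepsilon^{-1}(\delta_\varepsilon u\star\delta_\varepsilon v)$ extends smoothly to $\varepsilon=0$, where it is the group law. Apply the implicit function theorem there. By uniqueness of $\mathbf u$, the map $\mathbf u_\varepsilon$ extends smoothly, with $\mathbf u_0(z)=v^{-1}zw$.

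It follows that the $j$-th component of $\mathbf u$ has order $\ge d_j$ in $(v,w,z)$. Thus $\mathbf u_\varepsilon$ is tempered. The same argument applies to its inverse. Therefore, locally uniformly on $\mathcal O$,

$$|z|\le C(1+|\mathbf u_\varepsilon(z)|)^C\quad\text{when }\delta_\varepsilon\mathbf u_\varepsilon(z)\in\operatorname{supp}\chi.\tag{10}$$

**Proof of Theorem 1.** Put $x=\Phi_q(\delta_\varepsilon v)$, $y=\Phi_q(\delta_\varepsilon w)$ and $\sigma=\tau(w-v)$. The measure $\mathcal P[k](\varepsilon^2\sigma,x,\cdot)\mu$ is the image of

$$K(x,\varepsilon,u)E_x(\delta_\varepsilon u)\,du\quad\text{on }\{\tau=\sigma\}$$

under $u\mapsto\Phi_x(\delta_\varepsilon u)=\Phi_q(\delta_\varepsilon v\star\delta_\varepsilon u)$.

Substitute $u=\mathbf u_\varepsilon(z)$ with $z\in\mathfrak n$. The map becomes $z\mapsto e^{X_{\delta_\varepsilon w}}\Phi_q(\delta_\varepsilon z)$. Let $j_q(w)$ be the $\mu$-Jacobian of $e^{X_w}$ at $q$. Since $y=e^{X_{\delta_\varepsilon w}}q$, Lemma 10 gives $\Lambda\,\mathcal P[k](\varepsilon^2\sigma,x,y)=\int_{\mathfrak h(q,\varepsilon)}a'\,dz$, where

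$$a'=K(x,\varepsilon,\mathbf u_\varepsilon(z))\;\frac{E_x(\delta_\varepsilon\mathbf u_\varepsilon(z))\,|\det\partial_z\mathbf u_\varepsilon|\,\mathrm{Td}_q(\delta_\varepsilon z)}{j_q(\delta_\varepsilon w)} .$$

This is supported in $\delta_\varepsilon z\in\frac12B_1$, and we extend it by zero. The fraction is tempered and equals 1 at $\varepsilon=0$. By Lemma 8 and (10), $a'$ is a smooth Schwartz family, equal to $h(v^{-1}zw)$ at $\varepsilon=0$.

It remains to absorb the term $W$ in (9). The function $\Lambda^2$ is smooth, and $\Lambda\ge c|\varepsilon|^{ns}$ for $|\varepsilon|\le1$. Since $W$ is flat at $t=0$, the product $\Lambda\,W(\varepsilon^2\sigma,x,y)$ is smooth and flat at $\varepsilon=0$. The Gaussian $e^{-\pi|z|^2}$ has integral one over every subspace. So

$$a=a'-\Lambda(q,\varepsilon)\,W(\varepsilon^2\sigma,x,y)\,e^{-\pi|z|^2}$$

satisfies (3).

For $p_r$, omit $W$ and replace $K$ by $\chi(\delta_\varepsilon u)h(u)$. This changes the amplitude by $O(\varepsilon^\kappa)$. ∎

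**Proof of Corollary 2.** Write $X_l(q)=\sum_{i\in I,\,d_i\le d_l}\gamma_{li}X_i(q)$ for $1\le l\le N$. Define a projection $\Gamma_\varepsilon:\mathfrak n\to\mathfrak c$, polynomial in $\varepsilon$, by

$$\Gamma_\varepsilon e_l=\sum_i\varepsilon^{d_l-d_i}\gamma_{li}e_i.$$

Then $A_{q,\varepsilon}=A_{q,\varepsilon}\Gamma_\varepsilon$, so

$$\mathfrak h(q,\varepsilon)=\ker\Gamma_\varepsilon,\qquad\Lambda=|\varepsilon|^{Q(q)}\mu_q((X_i)_{i\in I})\det(\Gamma_\varepsilon\Gamma_\varepsilon^*)^{1/2}.$$

Thus $\mathfrak h$ and $|\varepsilon|^{Q(q)}/\Lambda$ are smooth across $\varepsilon=0$, and Theorem 1 gives the smoothness of $G$. Where the dimensions of the flag are constant, $I$ can be chosen locally constant and the $\gamma_{li}$ are smooth in $q$.

The subspace $\mathfrak h_0=\ker\Gamma_0$ is a graded complement of $\mathfrak c$. Hence $(z,x')\mapsto x^{-1}z(\sigma e_0+x')$ is a triangular polynomial bijection from $\mathfrak h_0\times\mathfrak c$ onto $\{\tau=\sigma\}$. Its Jacobian is that of $(z,x')\mapsto z+x'$, namely $\det(\Gamma_0\Gamma_0^*)^{-1/2}$. Since $h\ge0$ has mass one on the slice, $G(0,\sigma,x,\cdot)$ is a probability density as claimed. ∎

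To recover (1), use (2). Then $\Phi_q|_{\mathfrak c}$ is a privileged chart, and $\mathfrak h_0\backslash\mathfrak n$ is the nilpotentization [Be]. The function $G(0,\cdot)$ is the density of the projected diffusion, that is, $\hat e^q$. The homogeneity and parity of the $f_j^q$ follow from

$$G(\lambda\varepsilon,\sigma,x,x')=|\lambda|^{Q(q)}G(\varepsilon,\lambda^2\sigma,\delta_\lambda x,\delta_\lambda x').$$

For a change $\theta$ of privileged coordinates, $\delta_\varepsilon^{-1}\theta\delta_\varepsilon$ is smooth across $\varepsilon=0$. So (1) follows in every privileged chart.

## 7. Proof of Theorem 3

We are now in the horizontal case. Put $\|z\|=\sum|z_j|^{1/d_j}$ and $\hat\Delta=\sum_{i=1}^m\hat X_i^2$. We use two classical facts [VSC, Chapters III–IV]. The first is the Gaussian estimate

$$C^{-1}t^{-\nu/2}e^{-C\|z\|^2/t}\le h_t(z)\le Ct^{-\nu/2}e^{-\|z\|^2/(Ct)}.\tag{11}$$

The second is the Harnack inequality $|Yg(1,0)|\le C_Y\,g(2,0)$. It holds for every left-invariant differential operator $Y$ and every positive solution $g$ of $\partial_tg=\hat\Delta g$ on $(0,\infty)\times\mathfrak n$. If $Y$ is homogeneous of weight $l\ge0$, translation and scaling give

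$$|Yh_t(z)|\le C\theta^{-l/2}h_{t+\theta}(z)\qquad(0<\theta\le t).\tag{12}$$

We need a bound by $h_t(z)$ at the same time $t$.

**Lemma 11.** For such $Y$,

$$|Yh_t(z)|\le Ct^{-l/2}\big(1+\|z\|/\sqrt t\big)^{2l}h_t(z).$$

*Proof.* By scaling, take $t=1$. Put $\rho=1+\|z\|$ and $f(\zeta)=h_\zeta(z)$. Write $e^{\zeta\hat\Delta}=e^{\hat\Delta/8}e^{(\zeta-1/4)\hat\Delta}e^{\hat\Delta/8}$. By the spectral theorem, $f$ extends holomorphically to $\operatorname{Re}\zeta>1/4$, with $|f|\le\|h_{1/8}\|_2^2$. By (11) and by (12) with $l=0$,

$$|f|\le Ce^{C\rho^2}f(1)\ \text{ on this half-plane},\qquad |f|\le Cf(1)\ \text{ on }[1/2,1].$$

Consider the subharmonic function $\log|f(1+\omega^2/2)|$ on the half-disc $|\omega|<1$, $\operatorname{Re}\omega>0$. The map $\omega\mapsto1+\omega^2/2$ sends the diameter into $[1/2,1]$. The harmonic measure of the arc, seen from $\omega\in(0,1)$, is $\frac4\pi\arctan\omega\le2\omega$. The maximum principle therefore gives

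$$f(1+\omega^2/2)\le Ce^{2C\rho^2\omega}f(1)\qquad(0<\omega\le1).$$

Take $\omega=\rho^{-2}$ and apply (12) with $\theta=\rho^{-4}/2$. ∎

In the rest of the proof, $q$ lies in a compact subset of $U$ and $t$ is small.

**Step 1: a lower bound for $p_r$.** Suppose $d(q,y)\le t^\alpha$, and put $\ell=2t^\alpha$. Join $q$ to $y$ in time one by a curve $\dot x=\ell\sum_{i=1}^m\beta_iX_i$ with $|\beta|\le1$.

Drive the rescaled fields $\ell\delta_\ell^*\tilde X_i$ from $0$ with the same controls. By (6) these fields converge to $\hat X_i$, so the trajectory stays bounded by Gronwall's inequality. Hence $y=\Phi_q(z_0)$ for some $z_0\in\mathfrak n$ with $\|z_0\|\le Ct^\alpha$.

Near $0$, the fibres of $\Phi_q|_{\mathfrak n}$ are uniformly smooth graphs. The part of the fibre within Euclidean distance $t^r$ of $z_0$ thus has measure at least $ct^{r(N-n)}$. On that part, $\|z\|\le Ct^\alpha$ and $\chi(te_0+z)=1$. By (11), there is $C_1>0$ such that

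$$p_r(t,q,y)\ge\gamma(t):=\exp(-C_1t^{2\alpha-1})\qquad\text{when }d(q,y)\le t^\alpha.\tag{13}$$

**Step 2: the residual.** Here $\tilde D_0=\hat X_0$, because $E_q$ and $\Phi_q$ do not depend on $\tau$. By Lemma 6 and the Leibniz rule, $\tilde L^*-\hat L^*$ is a finite sum of terms

$$(\text{bounded function})\cdot(Y'c)\,Y.$$

In each term $c$ has order $\ge r$, and $Y,Y'$ are left-invariant on $\mathfrak n$, of weights $l,l'$ with $l+l'\le2s$.

On bounded sets, Lemma 11 gives $|Yh_t|\le Ct^{-3l/2}h_t$. Let $C_2$ be a large constant. Where $\|z\|\le C_2t^\alpha$, we have $\chi=1$ and $|Y'c|\le Ct^{\alpha(r-l')}$. Since $\hat L^*h=0$ for $t>0$, in this region

$$|\tilde L^*(\chi h)|\le Ct^{\alpha r-3s}\chi h.$$

On the rest of $\operatorname{supp}\chi$, Lemma 11 and (11) give

$$|\tilde L^*(\chi h)|\le Ct^{-C}\exp(-C_2^2t^{2\alpha-1}/C),$$

with $C$ independent of $C_2$. Choose $C_2$ so that this is $O(\gamma(t)^4)$.

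Now apply (7). For some nonnegative $\phi\in C_c^\infty(\Omega)$ and **all** $y$,

$$|(\partial_t-L_y^*)p_r|\le\eta(t)\,p_r+\gamma(t)^4\phi(y),\qquad\eta(t)=Ct^{\alpha r-3s}.\tag{14}$$

**Step 3: comparison.** Put $S(t)=\int_0^t\eta$ and $P_\pm=e^{\pm S}p_r$. By (14), for small $t$,

$$\pm(\partial_t-L^*)P_\pm\ge-2\gamma^4\phi.$$

Apply (8) to $P_\pm$ with $f\ge0$. The semigroup preserves positivity and $\gamma$ is increasing, so

$$\pm(P_\pm-p)(t,q,\cdot)\ge-2\gamma(t)^2\int_0^t\gamma(\sigma)^2e^{(t-\sigma)\mathcal L^*}\phi\,d\sigma .$$

The function $\gamma^2$, extended by zero, is smooth on $\mathbb R$. By Lemma 9 the last integral is locally bounded. Hence

$$e^{-S}p_r-C\gamma^2\le p\le e^{S}p_r+C\gamma^2 .$$

Divide by $p_r$ and use (13). We get $p/p_r=1+O(S(t)+\gamma(t))=1+O(t^{1+\alpha r-3s})$. ∎

## 8. Proofs of Theorem 4 and Corollary 5

**Proof of Theorem 4.** When $X_z(q)=0$ we have $E_q(z)=e^{b_z(q)}$. By Lemma 10, the integral in (4) is therefore exactly $\Lambda\,p_r(t,q,q)$. Theorem 1, with $v=0$ and $w=e_0$, gives $\Lambda\,(p-p_r)(t,q,q)=O(\varepsilon^\kappa)$.

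By Taylor's formula, the factor multiplying $h_1(z)$ in (4) is

$$1+\varepsilon\,\ell_q(z)+O\big(\varepsilon^2(1+|z|)^C\big),$$

with $\ell_q$ linear. Self-adjointness of $\hat\Delta$ gives $h_1(-z)=h_1(z)$. So $h_1\ell_q$ has integral zero over **every** linear subspace, and

$$\Lambda\,p_r(t,q,q)=\int_{\mathfrak h(q,\varepsilon)}h_1\,dz+O(\varepsilon^2).$$

The function $\mathfrak h\mapsto\int_{\mathfrak h}h_1$ is continuous and positive on the compact space $\mathrm{Gr}$. These additive errors are therefore relative errors. This proves (4).

For $g\in\mathcal S(\mathfrak n)$, Fourier inversion applied to the image of $g\,dz$ under $A_{q,\varepsilon}$ gives

$$\frac1{\Lambda(q,\varepsilon)}\int_{\mathfrak h(q,\varepsilon)}g\,dz=(2\pi)^{-n}\int_{T_q^*M}\mathcal Fg(A_{q,\varepsilon}^*\xi)\,d\xi .\tag{15}$$

Since $\kappa\ge2$ when $r\ge s+1$, this proves (5).

A generator with zero vector part does not affect the main term of (5). Indeed, $A_{q,\varepsilon}$ vanishes on the ideal it generates, and the quotient map sends $h_1\,dz$ to the heat measure of the free nilpotent group on the other generators. In particular, appending $D_{m+1}=1$ leaves the main term unchanged and multiplies $p$ by $e^t$. So the error $O(t)$ is optimal. ∎

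**Proof of Corollary 5.** Write $\Delta$ in the form (2). By the preceding paragraph, the extra generator can be dropped from (5). Integrating (5) over $M$ gives the trace formula. It also gives $\operatorname{Tr}e^{t\Delta}\asymp\int_M\Lambda(q,\sqrt t)^{-1}d\mu$.

By Hulanicki's theorem [Hu], $f\mapsto H_f$ is continuous from $\mathcal S([0,\infty))$ to $\mathcal S(\mathfrak n)$. For $g\in C^\infty[0,1]$, put $f(x)=e^{-x}g(e^{-x})$. Let $\Theta_t(g)$ be the difference between $\sum_jf(t\lambda_j)$ and the asserted main term, divided by $\operatorname{Tr}e^{t\Delta}$.

The sum is at most $\|g\|_\infty\operatorname{Tr}e^{t\Delta}$ in absolute value. Together with (15), this shows that the functionals $\Theta_t$ are equicontinuous on $C^\infty[0,1]$ for small $t$.

For the monomial $g(y)=y^{l-1}$ we have $H_f=h_l$. The trace formula at time $lt$ then gives $\Theta_t(g)\to0$. Polynomials are dense, so $\Theta_t(g)\to0$ for every $g$. Finally, every $f\in C_c^\infty(\mathbb R)$ has the form $e^{-x}g(e^{-x})$ on $[0,\infty)$. ∎

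## References

- [BA] G. Ben Arous, Développement asymptotique du noyau de la chaleur hypoelliptique sur la diagonale, *Ann. Inst. Fourier* 39 (1989).
- [Be] A. Bellaïche, The tangent space in sub-Riemannian geometry, *Progr. Math.* 144 (1996).
- [CHT1] Y. Colin de Verdière, L. Hillairet, E. Trélat, Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results, *Ann. H. Lebesgue* 4 (2021), 897–971.
- [CHT2] Y. Colin de Verdière, L. Hillairet, E. Trélat, Spectral asymptotics for sub-Riemannian Laplacians, arXiv:2212.02920.
- [CLTY] Y. Chen, H.-Q. Li, J.-C. Tang, J.-Y. Yang, Uniform heat kernel asymptotics for the Grushin operator, arXiv:2605.25622.
- [FP] C. Fefferman, D. H. Phong, Subelliptic eigenvalue problems, *Conference on Harmonic Analysis in Honor of A. Zygmund* (1983).
- [Go] R. Goodman, Lifting vector fields to nilpotent Lie groups, *J. Math. Pures Appl.* 57 (1978).
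- [Hö] L. Hörmander, Hypoelliptic second order differential equations, *Acta Math.* 119 (1967).
- [Hu] A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, *Studia Math.* 78 (1984).
- [KS] S. Kusuoka, D. Stroock, Applications of the Malliavin calculus III, *J. Fac. Sci. Univ. Tokyo* 34 (1987).
- [LMZ] H.-Q. Li, S.-C. Mao, Y. Zhang, Heat kernel asymptotics on the free step-two Carnot group with 3 generators, arXiv:2312.15168.
- [Mo1] O. Mohsen, Tangent groupoid and tangent cones in sub-Riemannian geometry, arXiv:2212.01652.
- [Mo2] O. Mohsen, Microlocal maximal hypoellipticity from the geometric viewpoint: I, arXiv:2601.22122.
- [NS] R. Neel, L. Sacchelli, Uniform, localized asymptotics for sub-Riemannian heat kernels, their logarithmic derivatives, and associated diffusion bridges, arXiv:2012.12888.
- [NSW] A. Nagel, E. Stein, S. Wainger, Balls and metrics defined by vector fields I, *Acta Math.* 155 (1985).
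- [Pa] E. Paoli, Small time asymptotic on the diagonal for Hörmander's type hypoelliptic operators, arXiv:1502.06361.
- [Pe] P. Perruchaud, Small time expansion for a strictly hypoelliptic kernel, arXiv:2301.06904.
- [Pi] P. Pigato, Density estimates and short-time asymptotics for a hypoelliptic diffusion process, arXiv:2004.06541.
- [RS] L. Rothschild, E. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).
- [Ta] S. Takanobu, Diagonal short time asymptotics of heat kernels for certain degenerate second order differential operators of Hörmander type, *Publ. RIMS* 24 (1988), 169–203.
- [VSC] N. Varopoulos, L. Saloff-Coste, T. Coulhon, *Analysis and Geometry on Groups*, Cambridge University Press, 1992.
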